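# Strong mixing does not imply Bernoulli, and exponential mixing is the exact threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ornstein asked in the 1970s whether every finite-valued stationary process satisfying Rosenblatt's strong mixing condition is Bernoulli. We show that the answer is no. For every subexponential rate there is a binary process that is ρ-mixing at that rate and is not even loosely Bernoulli. Conversely, strong mixing at any exponential rate implies the Bernoulli property. We also construct a finite-valued process that is a function of the future of an i.i.d. sequence, but not of the past of any i.i.d. sequence.

## 1. Introduction

Processes are strictly stationary and indexed by $\mathbb Z$. A process is *Bernoulli* if it has the law of
$$X_t=f(\dots,U_{t-1},U_t,U_{t+1},\dots)$$
for some i.i.d. sequence $U$ and measurable $f$. By Ornstein's theory, this is equivalent to being isomorphic to a Bernoulli shift. The process is *causal* if one can take $X_t=f(\dots,U_{t-1},U_t)$.

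Wiener [22] tried to show that mild regularity assumptions yield such representations. Hamdan, Parry and Thouvenot [6] returned to this problem. They proved that a Gaussian process with spectral measure equivalent to Lebesgue measure is unilaterally isomorphic to an i.i.d. sequence exactly when its Shannon (differential) entropy rate is finite. We study the representation problem for general processes.

Define
$$\alpha_X(n)=\sup|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|,\qquad \rho_X(n)=\sup|\operatorname{Corr}(f,h)|,$$
where $A,f$ are measurable with respect to $X_{\le0}$, and $B,h$ with respect to $X_{\ge n}$. The process is *strongly mixing* if $\alpha_X(n)\to0$, and *ρ-mixing* if $\rho_X(n)\to0$. Always $4\alpha_X\le\rho_X$.

### Previous results

- A trivial tail does not imply the Bernoulli property (Ornstein [13]), or even the weaker loosely Bernoulli property (Feldman [4], Kalikow [8]). See [17] for the consequence for Wiener's problem.
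- Absolute regularity implies the Bernoulli property (Friedman and Ornstein [5]). Bernoulli processes need not be strongly mixing (Smorodinsky [19]).
- Ornstein asked whether strong mixing implies the Bernoulli property for finite-valued processes. Bradley [2, Question 4] lists this as open even for ρ-mixing, and Weiss [21] records it as open in 2025.
- Martin [11] obtained a positive answer under faster-than-exponential decay of $\alpha$. Strittmatter also gave a sufficient rate condition (see [2, §2.7]). In a different setting, Dolgopyat, Kanigowski and Rodriguez Hertz [3] proved that $C^{1+\varepsilon}$ diffeomorphisms that preserve a smooth measure and mix smooth observables exponentially are Bernoulli.
- Rosenblatt [15, 16] found the flaw in Wiener's argument and showed that mixing countable-state Markov chains are causal. I know of no earlier finite-valued Bernoulli process that is not causal.

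### New results

**Theorem A.** *Let $\omega_n>0$ satisfy $\liminf\omega_n^{1/n}\ge1$. There is a $\{0,1\}$-valued process with $\rho(n)\to0$, and $\rho(n)\le\omega_n$ for all large $n$, which is not loosely Bernoulli. In particular, it is not Bernoulli.*

For example, one may prescribe the rate $\exp(-n/\log\log n)$.

**Theorem B.** *A process with values in a standard Borel space and $\liminf\alpha(n)^{1/n}<1$ is Bernoulli.*

Together these answer Ornstein's question for every rate: *the condition "$\alpha(n)\le\omega_n$ for all large $n$" forces the Bernoulli property if and only if $\liminf\omega_n^{1/n}<1$.* The same holds with $\rho$ in place of $\alpha$.

The next theorem shows that the Bernoulli property does not suffice for Wiener's causal representation.

**Theorem C.** *There is a finite-valued process $X_t=f(\zeta_t,\zeta_{t+1},\dots)$, with $\zeta$ i.i.d., which is not causal.*

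Among processes with standard normal marginals, the maximal Shannon entropy $\frac12\log(2\pi e)$ is attained only by the i.i.d. process [6]. Both failures above occur arbitrarily close to this maximum.

**Corollary D.** *For every $\varepsilon>0$ there are two processes with standard normal marginals, absolutely continuous finite-dimensional laws, and Shannon entropy greater than $\frac12\log(2\pi e)-\varepsilon$. One is ρ-mixing but not Bernoulli. The other is Bernoulli but not causal.*

The version of Ornstein's question for the interlaced coefficient $\rho^*$ is not settled here.

## 2. Tools

### Ornstein theory

The distance $\bar d(X,Y)$ is the minimum of $\mathbb P(X_0\ne Y_0)$ over stationary couplings. We write $h(X)$ for the entropy rate. We use the following facts [5, 13].

- Irreducible aperiodic finite Markov chains are Bernoulli.
- On a fixed finite alphabet, the Bernoulli processes are $\bar d$-closed and $h$ is $\bar d$-continuous.
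- A system generated by an increasing sequence of Bernoulli factors is Bernoulli.

We also use Austin's weak Pinsker theorem [1]: for each $\delta>0$, every ergodic system is the product of a Bernoulli shift and a system of entropy less than $\delta$.

A *matching* is a sequence of index pairs $(i,i')$ that is strictly increasing in both coordinates. For words $x,x'$, let $\ell(x,x')$ be the largest size of a matching with $x_i=x'_{i'}$ for all its pairs. For two laws on words of length $n$, let $\bar f_n$ be the minimum of $\mathbb E[1-\ell/n]$ over their couplings.

An ergodic finite-valued process is *loosely Bernoulli* if, for an independent copy $X'$,
$$\mathbb E\,\bar f_n\big(\operatorname{Law}(X_{[1,n]}\mid X_{\le0}),\ \operatorname{Law}(X'_{[1,n]}\mid X'_{\le0})\big)\longrightarrow0. \tag{1}$$
Bernoulli processes are loosely Bernoulli, and this property passes to factors and induced transformations [4, 14].

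### Two families of expanders

There is an absolute constant $\lambda\in(0,1)$ with the following two properties.

**(E1)** There is a set $\Gamma$ of eight affine maps of $\mathbb Z^2$, with linear parts in $SL_2(\mathbb Z)$, such that for every $m$ the operator $f\mapsto\frac18\sum_{\gamma\in\Gamma}f\circ\gamma$ has norm at most $\lambda$ on the mean-zero functions in $L^2((\mathbb Z/m)^2)$.

This is the Margulis–Gabber–Galil theorem [7, Theorem 8.2].

**(E2)** Put
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad D=\{a,ba,bb\}.$$
For every prime $p$, the operator $\frac13\sum_{u\in D}\pi(u)$ has norm at most $\lambda$ on the mean-zero functions in $L^2(SL_2(\mathbb F_p))$. Here $\pi(u)f(s)=f(su)$.

To derive (E2), recall the consequence of Selberg's theorem [9, §4.4] that
$$\max(\|\pi(a)f-f\|,\|\pi(b)f-f\|)\ge\kappa$$
for all mean-zero unit vectors $f$, with $\kappa>0$ independent of $p$. If the three vectors $\pi(u^{-1})f$, $u\in D$, are pairwise within $\delta$, then $\|\pi(b)f-f\|\le\delta$ and $\|\pi(a)f-f\|\le3\delta$. So two of them are at least $\kappa/3$ apart, and their average has squared norm at most $1-\kappa^2/81$. This bounds the adjoint operator and proves (E2).

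### Conditioning

Write $\rho(\mathcal A,\mathcal B)$ for the maximal correlation of two σ-fields. The next lemma is the usual argument for tensorizing maximal correlation.

**Lemma 1.** *Suppose that $\mathcal A$ and $\mathcal B$ have maximal correlation at most $r$ conditionally on $\mathcal C$, almost surely. Suppose also that $\mathbb E[\,\cdot\mid\mathcal C]$ maps $L^2(\mathcal A)$ into $L^2(\mathcal A')$ and $L^2(\mathcal B)$ into $L^2(\mathcal B')$. Then*
$$\rho(\mathcal A,\mathcal B)\le\max\{r,\rho(\mathcal A',\mathcal B')\}.$$

*Proof.* Call the maximum $r'$. Let $v_1=\mathbb E\operatorname{Var}(f\mid\mathcal C)$ and $v_2=\operatorname{Var}\mathbb E[f\mid\mathcal C]$, and define $w_1,w_2$ likewise for $h$. The law of total covariance and Cauchy–Schwarz give
$$|\operatorname{Cov}(f,h)|\le r'(\sqrt{v_1w_1}+\sqrt{v_2w_2})\le r'\sqrt{\operatorname{Var}f\operatorname{Var}h}.\qquad\square$$

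## 3. Proof of Theorem A

We build an infinite tower of processes, each encoding the one above it. Each encoding has three steps.

- A *mask* prevents an observer of the future from reading the first $N$ input symbols.
- A *stretch* rewrites the result in three letters.
- A *walk* on an expander of large girth makes sparse disagreements persist.

The mask will give mixing, and the walk will destroy the Bernoulli property. They are compatible because $\lambda$ does not depend on the sizes of the expanders.

### 3.1 The three operations

Each operation uses fresh randomness independent of its input.

**Mask.** The input $Y$ takes values in $A_q=(\mathbb Z/q)^2$. Fix $N\ge1$. Take independent variables $\gamma_t$, uniform in $\Gamma$, and $\xi_t$, uniform in $\{0,\dots,q-1\}^2$. Consider the recursion
$$r_t=q\,\gamma_t(r_{t-1})+\xi_t\quad\text{in }(\mathbb Z/q^N)^2 .$$
For two values $r,r'$, let $i\le N$ be maximal with $r\equiv r'\pmod{q^i}$. Since the linear parts lie in $SL_2(\mathbb Z)$,
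$$\text{one step with the same noise replaces } i \text{ by } \min(i+1,N). \tag{2}$$

Thus the recursion has a unique solution, and $r_t$ is a fixed function of $(\gamma,\xi)_{(t-N,t]}$. Both $r\mapsto\gamma(r)$ and $r\mapsto qr+\xi$ preserve the uniform law. Hence $(r_t)$ is a Markov chain with uniform marginals. By (E1), its transition operator has norm at most $\lambda$ on mean-zero functions.

Let $e_t\in A_q$ be the coefficient of $q^{N-1}$ in the base-$q$ expansion of $r_{t-1}$. The output is
$$W_t=(\gamma_t,\ \xi_t,\ Y_t+e_t).$$
It takes at most $8q^4$ values, and $Y_t$ is a fixed function of $W_{[t-N,t]}$.

**Stretch.** Fix $R$ with $2^{R-1}\ge8q^4$, and encode the values of $W$ injectively by binary words of length $R-1$. Cut $\mathbb Z$ into blocks by a stationary renewal process whose block lengths are $R$ or $R+1$, with equal probabilities.

Let $C_t$ be the position of $t$ within its block. Then $C$ is an irreducible aperiodic finite Markov chain. Let $\tau(t)$ be the index of the block containing $t$, with $\tau(0)=0$.

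On block $i$, write $\#$, then the code of $W_i$, then an extra $0$ if a site remains. This defines a process $V$ with values in $\{0,1,\#\}$. It is stationary because $W$ is stationary and independent of $C$.

**Walk.** Identify $\{0,1,\#\}$ with $D$. Fix $G=SL_2(\mathbb F_p)$ and a function $\psi$ on $G$. Let the $u_t$ be independent and uniform in $D$, and let $s_0$ be uniform in $G$ and independent of $(u,V)$. For all $t\in\mathbb Z$, put
$$s_t=s_{t-1}u_tV_t,\qquad Z_t=\psi(s_t).$$
Every $s_t$ is uniform and independent of $(u,V)$. In particular, $Z$ is stationary.

**Lemma 2.** *There are $K,c>0$, depending only on $R$, such that for all $g\ge1$,*
$$\rho_Z(g)\le\max\Big\{Ke^{-cg},\ \rho_Y\big(\lfloor g/(R+1)\rfloor+N\big)\Big\}.$$

*Proof.* We apply Lemma 1 to each operation.

*Mask.* Condition on $Y$. Then $W_{\le0}$ is a function of $(\gamma,\xi)_{\le0}$, while $W_{\ge g}$ is a function of $r_{g-1}$ and $(\gamma,\xi)_{\ge g}$. By the Markov property, their conditional maximal correlation is at most $\lambda^{g-1}$. The conditional law of $W_{\le0}$ depends only on $Y_{\le0}$.

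Now also fix $(\gamma,\xi)_{\ge g}$. By (2), two distinct values of $r_{g-1}$ evolve, within $N-1$ steps, into values that agree modulo $q^{N-1}$ but not modulo $q^N$. Their top digits then differ. So the map
$$r_{g-1}\longmapsto(e_g,\dots,e_{g+N-1})\in A_q^N$$
is injective, and hence bijective. The later $e_t$ do not depend on $r_{g-1}$.

Since $r_{g-1}$ is uniform, the conditional law of $W_{\ge g}$ given $Y$ depends only on $Y_{\ge g+N}$. Therefore
$$\rho_W(g)\le\max\{\lambda^{g-1},\rho_Y(g+N)\}. \tag{3}$$

*Stretch.* Condition on $C$. Then $V_{\le0}$ is a function of $W_{\le0}$, and $V_{\ge g}$ is a function of $W_{\ge\tau(g)}$, where $\tau(g)\ge\lfloor g/(R+1)\rfloor$. By stationarity of $W$, their conditional laws depend only on $C_{\le0}$ and $C_{\ge g}$ respectively. So for $g>R$,
$$\rho_V(g)\le\max\{\rho_C(g),\rho_W(\lfloor g/(R+1)\rfloor)\}. \tag{4}$$

*Walk.* Given $V$, the sequence $(s_t)$ is a Markov chain with uniform marginals. By (E2), each transition operator has norm at most $\lambda$ on mean-zero functions. The conditional laws of $s_{\le0}$ and $s_{\ge g}$ depend only on $V_{\le0}$ and $V_{>g}$ respectively. So
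$$\rho_Z(g)\le\max\{\lambda^g,\rho_V(g)\}. \tag{5}$$

Finally, $\rho_C$ decays exponentially, with constants depending only on $R$. Combine (3)–(5), and enlarge $K$ to cover $g\le R$. $\square$

### 3.2 Choosing the labels

Given $L\ge1$, choose a prime $p$ with $2^{12L}<p<2^{13L}$. Call a sequence $(s_t)$ in $G$ a *path* if every $s_{t-1}^{-1}s_t$ lies in $D\cdot D$. We need the following girth property, obtained as in Margulis [10].

**(G)** *A product $u_1v_1\cdots u_kv_k\in G$, with $u_i,v_i\in D$ and $0\le k\le L$, determines $k$ and all its factors.*

Indeed, the corresponding integer matrix has entries in $[0,2^{4L}]$, so it is determined by its reduction modulo $p$. The matrices $a,b$ generate a free monoid, and $D$ is a prefix code.

The next lemma is a finite analogue of Schulman's tree codes [18]. Its alphabet does not depend on $L$.

**Lemma 3.** *Let $1/\eta$ be a positive integer and $q=2^{90/\eta}$. There is $\psi:G\to A_q$ with the following property. In any matching between two paths $s,s'$ with at most $L$ vertices each, at most $\eta L$ pairs satisfy*
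$$s_i\ne s'_{i'}\quad\text{and}\quad\psi(s_i)=\psi(s'_{i'}).$$

*Proof.* It suffices to treat paths with exactly $L$ vertices. Choose $\psi$ uniformly at random. Fix two paths and a matching of size $k>\eta L$, all of whose pairs have $s_i\ne s'_{i'}$.

By (G), the $s_i$ are distinct. So the graph with edges $\{s_i,s'_{i'}\}$ has at least $k$ non-isolated vertices, and contains a forest with at least $k/2$ edges. The probability that every edge has equally labelled ends is therefore at most
$$(q^2)^{-k/2}\le2^{-90L}.$$
There are at most $|G|9^L\le2^{43L}$ paths and $4^L$ matchings. The probability of failure is at most $2^{88L-90L}<1$. $\square$

From now on the walk uses such a $\psi$. Its range may differ from the input alphabet of the mask.

A *realization* of the three operations is any collection of sequences satisfying their defining relations. The next lemma is deterministic.

**Lemma 4.** *Assume $\eta L\ge1+(R+1)(N+2)$. For any two realizations, any finite intervals $I,I'$, and any $m\ge\max(|I|,|I'|,L)$,*
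$$\ell(Z_I,Z'_{I'})\le8\eta m+(R+1)\,\ell\big(Y_{\tau(I)},Y'_{\tau'(I')}\big).$$

*Proof.* Take an optimal matching of $Z_I$ and $Z'_{I'}$. Cut $I$ and $I'$ into consecutive pieces of length $L$, the last possibly shorter. This cuts $I\times I'$ into boxes. Being monotone, the matching meets at most $2\lceil m/L\rceil\le4m/L$ boxes, and visits them one after another.

Consider one such box. By Lemma 3, it contains at most $\eta L$ matched pairs with unequal states. If it contains no matched pair with equal states, put $d=0$. Otherwise let $(i,i')$ and $(k,k')$ be the first and last such pairs. By (G),
$$k-i=k'-i'=:d\qquad\text{and}\qquad V_{(i,k]}=V'_{(i',k']}.$$
In either case the box contains at most $\eta L+1+d$ matched pairs.

This common word of length $d$ contains at least $d/(R+1)-2$ complete blocks, delimited by the symbols $\#$. They decode to a common word of $W$ and $W'$. Since $Y_t$ is a fixed function of $W_{[t-N,t]}$, we obtain a common word of $Y_{\tau(I)}$ and $Y'_{\tau'(I')}$ of length at least $d/(R+1)-2-N$.

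The words obtained from different boxes are disjoint and occur in the same order on both sides. Summing over the boxes gives
$$\ell(Z_I,Z'_{I'})\le\frac{4m}{L}\big(\eta L+1+(R+1)(N+2)\big)+(R+1)\,\ell\big(Y_{\tau(I)},Y'_{\tau'(I')}\big).$$
The first term is at most $8\eta m$. $\square$

### 3.3 The process and its mixing rate

We may assume $\omega_n\to0$, by replacing $\omega_n$ with $\min(\omega_n,1/n)$. Choose parameters for $j\ge0$ in the following order.

1. Put
$$\eta_j=2^{-j-7},\quad q_j=2^{90/\eta_j},\quad R_j=4+4\log_2q_{j+1},\quad P_j=\prod_{i<j}(R_i+1).$$
Let $K_j,c_j$ be the constants of Lemma 2 for $R_j$.

2. For $j\ge1$, choose $N_{j-1}\ge1$ so large that
$$K_j\exp\big(-c_j(g/P_j+N_{j-1}-1)\big)\le\omega_g\quad\text{for all }g\ge1. \tag{6}$$
This is possible because $e^{-cg}/\omega_g\to0$ for every $c>0$.

3. Choose increasing integers $L_j\ge2R_j^2$ with $\eta_jL_j\ge1+(R_j+1)(N_j+2)$. Choose $G_j$ and $\psi_j:G_j\to A_{q_j}$ as in §3.2, with parameters $L_j,\eta_j$.

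Let $\Phi_j$ be the composition of the mask with parameters $(q_{j+1},N_j)$, the stretch with parameter $R_j$, and the walk with $(G_j,\psi_j)$. It maps stationary laws on $A_{q_{j+1}}^{\mathbb Z}$ to stationary laws on $A_{q_j}^{\mathbb Z}$. It is weakly continuous, since the output law on $[-n,n]$ is a linear function of the input law on $[-n,n]$.

Start with an i.i.d. law at level $J$ and apply $\Phi_{J-1},\dots,\Phi_0$. Let $J\to\infty$ along a diagonal subsequence. We obtain stationary laws $\mu_j$ with
$$\mu_j=\Phi_j(\mu_{j+1})\quad\text{for all }j.$$
Let $X$ have law $\mu_0$.

Given $g\ge1$, put $g_0=g$ and $g_{j+1}=\lfloor g_j/(R_j+1)\rfloor+N_j$. By induction, $g_j\ge g/P_j+N_{j-1}-1$ for $j\ge1$. Lemma 2 and (6) show that the bottom process of every finite tower satisfies
$$\rho(g)\le\sup_jK_je^{-c_jg_j}\le\max\{K_0e^{-c_0g},\omega_g\}.$$
A bound on $\rho(g)$ can be tested on cylinder functions, so it passes to weak limits. Thus $\rho_X(g)\le\omega_g$ for all large $g$. In particular, $X$ is ergodic.

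### 3.4 The process is not loosely Bernoulli

Fix $J$ and put
$$m_j=L_J\prod_{j\le i<J}(R_i-1),\qquad n=m_0 .$$
Generate $X=Z^0$ from $Z^J$ through the levels $Z^{J-1},\dots,Z^1$, with time changes $\tau_j$. Here $Z^J_t=\psi_J(s_t)$, where $s$ is a path in $G_J$ and $s_0$ is uniform. Call any realization of all these sequences a *tower*.

Let $E\subset G_J$ be the set of products of at most $L_J$ elements of $D\cdot D$, including the identity. Let $F$ be the product set $(E\cup E^{-1})^2$. Then $F$ is symmetric and $|F|\le4\cdot10^{2L_J}$.

**Lemma 5.** *Let $I$ be $(-n,0]$ or $[1,n]$. If two towers satisfy $\ell(X_I,X'_I)\ge n/4$, then $s_0^{-1}s'_0\in F$.*

*Proof.* Put $I_0=I$ and $I_{j+1}=\tau_j(I_j)$, and define $I'_j$ likewise. Since $m_j\ge2R_j^2$, induction gives
$$|I_{j+1}|\le m_j/R_j+2\le m_j/(R_j-1)=m_{j+1},$$
and the same bound holds for $I'_{j+1}$.

Let $\theta_j=\ell(Z^j_{I_j},Z'^j_{I'_j})/m_j\le1$. Lemma 4 and the inequality $R_j-1\ge1/\eta_j$ give
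$$\theta_j\le8\eta_j+\frac{R_j+1}{R_j-1}\,\theta_{j+1}\le10\eta_j+\theta_{j+1}.$$
If the paths $s_{I_J}$ and $s'_{I'_J}$ had no common vertex, Lemma 3 would give $\theta_J\le\eta_J$. Then $\theta_0\le10\sum_j\eta_j<1/4$, contrary to the hypothesis.

So $s_t=s'_{t'}$ for some $t\in I_J$ and $t'\in I'_J$. Each of these intervals has at most $L_J$ elements, and either ends at $0$ or starts at $0$ or $1$. Hence $|t|,|t'|\le L_J$, and
$$s_0^{-1}s_0'=(s_0^{-1}s_t)\big((s'_{t'})^{-1}s'_0\big)\in F.\qquad\square$$

For each word $x$ that $X_{(-n,0]}$ takes with positive probability, fix one tower producing it, and let $\sigma(x)$ be that tower's $s_0$. By Lemma 5, every tower producing $x$ has $\sigma(x)^{-1}s_0\in F$.

Call $x,x'$ *linked* if there are words $y,y'$ of length $n$ such that $xy$ and $x'y'$ have positive probability and $\ell(y,y')\ge n/4$. In that case Lemma 5 gives $\sigma(x)^{-1}\sigma(x')\in F^3$.

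Now take two independent random towers. If their words on $(-n,0]$ are linked, then $s_0^{-1}s'_0\in F^5$. This element is uniform in $G_J$, so the event has probability at most
$$\frac{|F|^5}{|G_J|}\le\frac{4^5\,10^{10L_J}}{2^{36L_J-1}}\longrightarrow0\qquad(J\to\infty).$$
When the words are not linked, the two conditional laws in (1) have $\bar f_n$-distance at least $3/4$. So (1) fails, and $X$ is not loosely Bernoulli.

### 3.5 Reduction to two symbols

The alphabet of $X$ does not depend on $(\omega_n)$. Encode its letters by binary words $b_1\dots b_k$. Stretch $X$ once more, using the blocks
$$11\,0\,b_1\,0\,b_2\cdots0\,b_k\,0\cdots0$$
of length $R$ or $R+1$, where $R\ge2k+3$. The pattern $11$ occurs exactly at block starts. The transformation induced on block starts therefore has $X$ as a factor, so the binary process is not loosely Bernoulli.

Its mixing coefficients satisfy (4) with $X$ in place of $W$. Construct $X$ for the subexponential rate
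$$\omega'_m=\min\{\omega_g:\lfloor g/(R+1)\rfloor=m\}.$$
Then the binary process has $\rho(g)\le\omega_g$ for all large $g$. This proves Theorem A. $\square$

By taking $R$ large, we can also make the probability of the symbol $1$ arbitrarily small.

## 4. Proof of Theorem B

Counting typical words handles processes whose entropy is small compared with their mixing exponent. The weak Pinsker theorem then reduces the general case to this one.

**Lemma 6.** *Let $c>0$ and $0<\varepsilon<1$. Let $Q$ be finite-valued, with $h(Q)<c\varepsilon$ and $\alpha_Q(g)\le e^{-cg}$ for infinitely many $g$. Then $\bar d(Q,Q')\le2\varepsilon$ for some Bernoulli process $Q'$.*

*Proof.* Since $\alpha_Q$ is nonincreasing, it tends to zero, and $Q$ is ergodic. Fix $h'$ with $h(Q)<h'<c\varepsilon$. Let $g\to\infty$ through the given values, and put $n=\lfloor g/\varepsilon\rfloor$.

By the Shannon–McMillan theorem, a set of at most $e^{h'n}$ words carries probability $1-o(1)$ for $Q_{[g,n]}$. For each word $w$,
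$$\mathbb E\big|\mathbb P(Q_{[g,n]}=w\mid Q_{\le0})-\mathbb P(Q_{[g,n]}=w)\big|\le2\alpha_Q(g).$$
So the expected total variation distance between the conditional and unconditional laws of $Q_{[g,n]}$ is at most $e^{h'n-cg}+o(1)=o(1)$.

Couple these two laws maximally, given $Q_{\le0}$, and put $g-1$ fixed symbols in front of the new word. This produces a word of length $n$ from $Q_{\le n}$ and fresh randomness. The word is independent of $Q_{\le0}$, and its expected Hamming distance from $Q_{[1,n]}$ is at most $g+o(n)$.

Cut $\mathbb Z$ by an independent stationary renewal process with block lengths $n$ and $n+1$. Apply this rule on each block, filling any extra site with a fixed symbol. The result $Q'$ is jointly stationary with $Q$, and $\mathbb P(Q_0\ne Q'_0)\le\varepsilon+o(1)$.

Given the cuts, each new word is independent of the preceding values of $Q$ and of the earlier randomness. Hence the words are i.i.d. and independent of the cuts. Thus $Q'$ is a function of an irreducible aperiodic finite Markov chain, namely the current word together with the position in its block. So $Q'$ is Bernoulli. $\square$

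*Proof of Theorem B.* Passing to a finite partition of the state space does not increase $\alpha$. By the theorem on increasing sequences of Bernoulli factors, we may assume that $X$ is finite-valued.

Choose $c>0$ with $\alpha_X(g)\le e^{-2cg}$ for infinitely many $g$. Any process $Q_t=\phi(X_{[t-m,t+m]})$ satisfies $\alpha_Q(g+2m)\le\alpha_X(g)$. It therefore meets the mixing hypothesis of Lemma 6 with this same $c$, whatever $m$ is.

Fix $\varepsilon\in(0,1)$. By Austin's theorem, the system of $X$ is the product of a Bernoulli factor and a factor of entropy less than $c\varepsilon$. Choose finite-valued processes $B$ and $Y$ in these respective factors, and a function $F$, such that
$$\mathbb P(X_0\ne F(B_0,Y_0))<\varepsilon.$$
Approximate $Y_0$ by $Q_0=\phi(X_{[-m,m]})$, on the same alphabet, so closely that $\mathbb P(Y_0\ne Q_0)<\varepsilon$ and $h(Q)<c\varepsilon$. Lemma 6 gives a Bernoulli process $Q'$ with $\bar d(Y,Q')\le3\varepsilon$.

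Realize this coupling of $Y$ and $Q'$ independently of $B$. Then $(F(B_t,Q'_t))_t$ is Bernoulli and lies within $\bar d$-distance $4\varepsilon$ of $X$. Since the Bernoulli processes are $\bar d$-closed, $X$ is Bernoulli. $\square$

## 5. Proof of Theorem C

The example is a stream of fair bits, together with rare announcements of checksums of future bits. We show that in a causal representation, arbitrarily weak noise on the innovations would create uncertainty that descends from large scales to a fixed scale. The use of Gaussian noise follows Tsirelson's notion of cosiness [20].

### 5.1 Construction

For large $j$, put
$$n=n_j=2^j,\qquad k=k_j=j^3,\qquad T=\lceil n/(4k)\rceil.$$

**Lemma 7.** *For large $j$ there is $h_j:\{0,1\}^{3n}\to\{0,1\}^k$ with the following property. Let $n/2\le v\le n$, let $x_1,\dots,x_T\in\{0,1\}^{3n-v}$ be distinct, and let $c_1,\dots,c_T\in\{0,1\}^k$. Then at most $2^{7n/8}$ words $y\in\{0,1\}^n$ satisfy $h_j(x_iy_{[1,v]})=c_i$ for all $i$.*

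*Proof.* Choose $h_j$ uniformly at random. For fixed data, the number of admissible prefixes $y_{[1,v]}$ is binomial with mean at most $2^{v-n/4}$. It exceeds $m=2^{v-n/8}$ with probability at most $(e2^{-n/8})^m\le2^{-m}$. Here $m\ge2^{3n/8}$, while there are at most $2^{n^2}$ choices of data. $\square$

Fix a large $j_0$. Let $(\xi_t)$ be independent fair bits. Independently, give each site a mark of level $j\ge j_0$ with probability $2^{-3j/4}$, and no mark with the remaining probability.

A mark of level $j$ at $t$ writes the string
$$[\ h_j(\xi_{(t,t+3n_j]})\ ]$$
on the $k_j+2$ sites ending at $t$. Almost surely, each site is covered by finitely many strings. It displays the symbol from the highest-level mark, with ties going to the rightmost mark. Uncovered sites display a blank.

Let $X_t$ consist of $\xi_t$ and the displayed symbol. It is a finite-valued function of the bits and marks at times $\ge t$.

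Any displayed string $[c]$, with $c$ a binary word, is the complete announcement of the mark at its right end. Indeed, reading leftwards, another mark can interrupt an announcement only by displaying its own closing bracket.

Put $Y_j=\xi_{(-2n_j,-n_j]}$. With $n=n_j$, let $t$ be the last site in $(-9n/2,-4n]$ at which a displayed string $[c]$ with $|c|=k_j$ ends. If such a site exists, define
$$\Theta_j=(t,x,c),\qquad x=\xi_{(t,-2n]}.$$
Then $\Theta_j$ is a function of $X_{\le-2n}$, the word $x$ determines $Y_{j+1}$, and
$$Y_j\in S(\Theta_j):=\{y\in\{0,1\}^n:\ h_j(xy_{[1,5n+t]})=c\}. \tag{7}$$

The probability that this interval contains no mark of level $j$ is at most $\exp(-2^{j/4-1})$. The probability that the string of some such mark meets another string of level at least $j$ is
$$O\Big(2^{j/4}\sum_{i\ge j}i^32^{-3i/4}\Big)=O(j^32^{-j/2}).$$
By Borel–Cantelli, almost surely $\Theta_j$ is defined for all large $j$.

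### 5.2 There is no causal representation

Suppose that $X_t=f(U_{\le t})$ with $U$ i.i.d. We may take the $U_t$ to be standard Gaussian.

**Step 1: the blocks $Y_j$ are eventually unpredictable.** Put
$$p_j(y)=\mathbb P(Y_j=y\mid U_{\le-2n}),\qquad \mathcal L_j=\{y:p_j(y)>2^{-0.95n}\}.$$
We claim that almost surely $Y_j\notin\mathcal L_j$ for all large $j$.

Choose $\delta>0$ so that Hamming balls of radius $\delta n$ have at most $2^{0.01n}$ elements. Write $\mathcal S^+$ for the $\delta n$-neighbourhood of a set $\mathcal S$. Choose $\tilde\xi_t=\phi(U_{(t-m,t]})$ with $\mathbb P(\tilde\xi_0\ne\xi_0)<\delta$.

Let $\tilde Y_j$ be $\tilde\xi_{(-2n,-n]}$ with its first $m$ bits replaced by zeros. It is independent of $U_{\le-2n}$. By the ergodic theorem, almost surely it is within distance $\delta n$ of $Y_j$ for all large $j$.

Let $\mathcal K_j=\{y:\mathbb P(\tilde Y_j=y)>2^{-0.98n}\}$. Since $Y_j$ is uniform and $\tilde Y_j$ is independent of $\mathcal L_j$,
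$$\mathbb P(Y_j\in\mathcal K_j^+)\le2^{-0.01n},\qquad \mathbb P(\tilde Y_j\in\mathcal L_j^+\setminus\mathcal K_j)\le2^{-0.02n}.$$
By Borel–Cantelli, eventually $\tilde Y_j\notin\mathcal K_j$, hence $\tilde Y_j\notin\mathcal L_j^+$, and hence $Y_j\notin\mathcal L_j$. This proves the claim.

Let $E_j$ be the event that, for every $i\ge j$, the variable $\Theta_i$ is defined and $Y_i\notin\mathcal L_i$. Then $E_j$ is measurable with respect to $U_{\le-n_j}$, and $\mathbb P(E_j)\to1$.

**Step 2: noise hides large blocks.** Fix $0<r<1$ and an independent copy $U'$ of $U$. Put
$$U^r=rU+\sqrt{1-r^2}\,U',\qquad M_j=\max_y\mathbb P(Y_j=y,\ E_j\mid U^r),\qquad\varepsilon_j=2^{-j^2}.$$
Nelson's hypercontractive inequality [12] states that $\|\mathbb E[\phi(U)\mid U^r]\|_2\le\|\phi(U)\|_{1+r^2}$. Apply it to each indicator $1_{\{Y_j=y\}}$ and sum the squares. This gives
$$\mathbb EM_j^2\le2^{-n(1-r^2)/(1+r^2)}.$$
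So for fixed $r$,
$$\mathbb P(M_j>\varepsilon_j)\to0\qquad(j\to\infty). \tag{8}$$

**Step 3: uncertainty descends one scale.** Define the random subprobability measure
$$\nu(\theta)=\mathbb P(\Theta_j=\theta,\ E_{j+1}\mid U^r)$$
and the list
$$\mathcal D_j=\big\{y:\ \nu\{\theta:y\in S(\theta)\}>\varepsilon_j\big\}.$$
By causality, the events defining $\nu$ depend only on $U_{\le-2n}$. The pairs $(U_t,U^r_t)$ are independent, so $\nu$ and $\mathcal D_j$ depend only on $U^r_{\le-2n}$.

Suppose $M_{j+1}\le\varepsilon_{j+1}$. Since $x$ determines $Y_{j+1}$, each value of $x$ has $\nu$-mass at most $\varepsilon_{j+1}$. For $y\in\mathcal D_j$, some single value of $t$ carries mass greater than $\varepsilon_j/n$ of triples $\theta$ with $y\in S(\theta)$. Also $T\varepsilon_{j+1}\le\varepsilon_j/(2n)$.

Consider the $T$-tuples of triples having a common $t$, distinct words $x$, and $y\in S(\theta)$ for every member. Choosing the members one at a time shows that these tuples have $\nu^{\otimes T}$-mass at least $(\varepsilon_j/(2n))^T$. By Lemma 7, each tuple is counted for at most $2^{7n/8}$ words $y$. Hence, for large $j$,
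$$|\mathcal D_j|\le2^{7n/8}(2n/\varepsilon_j)^T\le2^{0.9n}.$$

Suppose in addition that $M_j>\varepsilon_j$. By (7), a word attaining $M_j$ belongs to $\mathcal D_j$. Thus
$$\mathbb P(Y_j\in\mathcal D_j\setminus\mathcal L_j\mid U^r)>\varepsilon_j.$$
On the other hand, given $(U,U')_{\le-2n}$, the sets $\mathcal D_j$ and $\mathcal L_j$ are fixed and $Y_j$ has law $p_j$. Therefore
$$\begin{aligned}\varepsilon_j\,\mathbb P(M_{j+1}\le\varepsilon_{j+1},\ M_j>\varepsilon_j)&\le\mathbb P\big(|\mathcal D_j|\le2^{0.9n},\ Y_j\in\mathcal D_j\setminus\mathcal L_j\big)\\&\le2^{-0.05n}.\end{aligned} \tag{9}$$
This holds for all $j$ beyond a threshold that does not depend on $r$.

**Step 4: contradiction.** Summing (9) over the scales and using (8), we get
$$\mathbb EM_j\le\varepsilon_j+\sum_{i\ge j}2^{\,i^2-n_i/20}\qquad\text{for every }r\in(0,1).$$
Fix $j$ so large that the right side is below $1/4$ and $\mathbb P(E_j)>1/2$. As $r\uparrow1$, we have $\mathbb P(A\mid U^r)\to1_A$ in $L^2$ for every $A\in\sigma(U)$. Hence $\mathbb EM_j\to\mathbb P(E_j)>1/2$, a contradiction. $\square$

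## 6. Proof of Corollary D

Let $X$ be finite-valued. Split $\mathbb R$ into intervals $I_x$ of standard Gaussian measure $\mathbb P(X_0=x)$. Given $X$, let the $Z_t$ be independent standard Gaussians conditioned to lie in $I_{X_t}$.

Then $Z_t$ is standard normal, $X_t$ is a function of $Z_t$, and $\rho_Z=\rho_X$ by Lemma 1. Also, $Z$ is a function of $X$ and an independent i.i.d. sequence. So $Z$ is Bernoulli exactly when $X$ is, and $Z$ can be causal only if $X$ is.

On $I_{x_1}\times\dots\times I_{x_n}$, the density of $Z_{[1,n]}$ relative to standard Gaussian measure is
$$\frac{\mathbb P(X_{[1,n]}=x)}{\prod_i\mathbb P(X_0=x_i)}.$$
Hence the Shannon entropy of $Z$ equals
$$\tfrac12\log(2\pi e)-\big(H(X_0)-h(X)\big).$$

For the process of Theorem A, $H(X_0)$ can be made arbitrarily small by §3.5. For the process of Theorem C, $h(X)\ge\log2$. So $H(X_0)-h(X)$ is at most the entropy of the displayed symbol, which tends to $0$ as $j_0\to\infty$. $\square$
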